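\documentclass[12pt, reqno, a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eee}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\DeclareMathOperator{\per}{per}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Large deviations for spin systems on sparse random graphs]{Large deviations for the partition function of spin systems on sparse random graphs}
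\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a large deviation principle, covering both tails, for the free energy of an arbitrary finite spin system with soft pair interactions on the Erd\H{o}s--R\'enyi graph of bounded mean degree. In particular, every real moment of the partition function has an exponential growth rate. On random regular graphs we show that downward deviations of the log-partition function, the independence number and the maximum cut are superexponentially unlikely. These results come from a large deviation principle for the random graph itself in the local-global topology, whose rate function is expressed through two entropies of processes on the tree.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a finite set of spins, let $J\colon A^2\to\R$ be symmetric, and let $g$ be a continuous function on the probability measures on $A$. On a multigraph $G$ with vertex set $[N]=\{1,\dots,N\}$ we consider the Hamiltonian and the partition function
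\begin{equation}\label{eq:Z}
-H_G(\sigma)=\sum_{uv\in E(G)}J(\sigma_u,\sigma_v)+Ng\Big(\frac1N\sum_{v}\delta_{\sigma_v}\Big),
\qquad
Z(G)=\sum_{\sigma\in A^N}\eee^{-H_G(\sigma)} .
\end{equation}
The inverse temperature is absorbed in $J$ and $g$, and we impose no sign or convexity condition. Examples are the Ising and Potts models with either sign of the interaction. The independence number, the maximum cut and the minimum bisection arise as ground state energies $\max_\sigma(-H_G(\sigma))$.

When $G$ is random, one would like to know how $Z(G)$ is distributed and which features of the graph cause its deviations. For the ferromagnetic Ising model on the Erd\H{o}s--R\'enyi graph $G(N,p)$, introduced in \cite{BG}, Kabluchko, L\"owe and Schubert \cite{KLS} settled this on the scale of typical fluctuations, at high temperature and for $Np\to\infty$. They found Gaussian limits driven by simple edge counts. Limit laws for the same model with $Np$ constant were obtained in \cite{CKRZZ,PS}. For constant $Np$ and interactions with a suitable convexity, the limit of $N^{-1}\log Z$ exists by interpolation \cite{BGT,Ga}, and for a class of diluted spin glasses it is given by the M\'ezard--Parisi formula \cite{OAI,Pa}.

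This paper treats deviations of $\log Z$ of order $N$, and with them the moments $\E Z^s$, $s\in\R$, on which the replica method is based. For diluted models these have been studied by non-rigorous methods \cite{PR,Ri}. Rigorous results for Gaussian mean-field models include \cite{Ta} and \cite{HS}; the latter contains superexponential lower tail bounds for spherical spin glasses.

For dense graphs, such questions are answered by the large deviation principle (LDP) of Chatterjee and Varadhan \cite{CV}, which holds in a topology that makes free energies continuous. For sparse graphs, Bordenave and Caputo \cite{BC} proved an LDP in the local weak topology. That topology is too coarse for our purpose: a random regular graph and a random bipartite regular graph have the same local limit but different maximum cuts. The appropriate topology is the local-global one of Hatami, Lov\'asz and Szegedy \cite{HLS}, and our main result is an LDP in it. We begin with two consequences. All LDPs below have speed $N$.

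\begin{theorem}\label{thm:ER}
Let $c>0$ and $G_N=G(N,c/N)$. For all $A,J,g$, the sequence $N^{-1}\log Z(G_N)$ satisfies an LDP with a good rate function, and
\[
\Lambda(s)=\lim_{N\to\infty}\frac1N\log\E Z(G_N)^s
\]
exists and is finite for every $s\in\R$. The ground state energy divided by $N$ also satisfies an LDP with a good rate function.
\end{theorem}

The function $\Lambda$ is a limit of the variational expressions in Theorem~\ref{thm:F} below. On regular graphs the two tails behave very differently. We call a sequence $p_N$ \emph{superexponentially small} if $N^{-1}\log p_N\to-\infty$.

\begin{theorem}\label{thm:reg}
Let $d\ge3$ and let $G_N$ be a uniformly random $d$-regular graph on an even number $N$ of vertices. For all $A,J,g$, the sequence $N^{-1}\log Z(G_N)$ converges in probability to a constant $\Phi$, and for every $\eps>0$
\[
\P\big(\log Z(G_N)\le N(\Phi-\eps)\big)\quad\text{is superexponentially small.}
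\]
The same holds for the ground state energy. In particular, it is superexponentially unlikely that the independence number or the maximum cut is $\eps N$ below its typical value, or that the minimum bisection is $\eps N$ above its typical value.
\end{theorem}

Martingale concentration gives only the bound $\eee^{-C\eps^2N}$ here. To state the main result we need some notation. Fix $d\ge3$ and let $N$ be even. Let $\cG_N$ be the set of $d$-tuples $G=(G_1,\dots,G_d)$ of perfect matchings of $[N]$, viewed as $d$-regular multigraphs. Let $\T=\langle s_1,\dots,s_d\mid s_i^2=o\rangle$, with identity $o$. We view $\T$ as a tree with edges $\{x,xs_i\}$. It acts on $[N]$ from the right by $v\cdot s_i=G_i(v)$. A colouring $\sigma\in A^N$ has the empirical measure
\[
L_{G,\sigma}=\frac1N\sum_{v=1}^N\delta_{(\sigma_{v\cdot x})_{x\in\T}} .
\]
It belongs to the compact space $\cI(A)$ of laws on $A^\T$ that are invariant under left translations. A \emph{process} is a random element of $A^\T$ with such a law. We write functionals of the law as functionals of the process.

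Let $B_R$ be the ball of radius $R$ around $o$, and let $E_R^i=B_R\cup s_iB_R$. From now on $H$ denotes Shannon entropy. Bowen's $f$-invariant \cite{Bo1} of a process $X$ is
\[
f(X)=\lim_{R\to\infty}F_R(X),\qquad F_R(X)=(1-d)H(X_{B_R})+\frac12\sum_{i=1}^dH(X_{E_R^i}).
\]
Let $\phi\colon\T\to\R$ be a random height function whose increments along the edges are independent and uniform on $[-1,1]$. For a process $(\omega,\sigma)$ with two components, put
\begin{equation}\label{eq:h}
h(\sigma|\omega)=\E_\phi\,H\big(\sigma_o\,\big|\,(\omega_x)_{x\in\T},\ (\sigma_x)_{x\colon\phi_x<\phi_o}\big).
\end{equation}
We call $(\omega,\sigma)$ a \emph{free extension} of $\omega$ if $f(\omega)>-\infty$ and
\[
f(\omega,\sigma)\ge f(\omega)+h(\sigma|\omega).
\]

Now let $\Omega$ be a finite set and let $(G,\omega)$ be uniform on $\cG_N\times\Omega^N$. The labels $\omega$ carry additional disorder, and $|\Omega|=1$ is allowed. The local-global type of $(G,\omega)$ records the statistics of all its colourings:
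\[
\cK(G,\omega)=(\cK_q)_{q\ge1},\qquad \cK_q=\{L_{G,(\omega,\sigma)}\colon\sigma\in[q]^N\}.
\]
It lies in the space $\mathbb K$ of sequences $K=(K_q)$ of nonempty closed sets $K_q\subset\cI(\Omega\times[q])$. With the product of the Hausdorff topologies, $\mathbb K$ is compact and metrizable. Write $(\omega,\sigma)\in K$ if the law of $(\omega,\sigma)$ lies in the relevant $K_q$. Call $K$ \emph{admissible} if:
\begin{itemize}
\item[(K1)] it is closed under applying maps $[q]\to[q']$ to the colours;
\item[(K2)] any two of its members are the marginals $(\omega,\sigma)$ and $(\omega,\sigma')$ of a member $(\omega,(\sigma,\sigma'))$;
\item[(K3)] if $(\omega,\sigma,\sigma')$ is a free extension of $(\omega,\sigma)\in K$, then $(\omega,\sigma')\in K$.
\end{itemize}

\begin{theorem}\label{thm:LDP}
The sequence $\cK(G,\omega)$ satisfies an LDP in $\mathbb K$. The rate function is $I(K)=\infty$ if $K$ is not admissible, and otherwise
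\[
I(K)=\sup_{(\omega,\sigma)\in K}\Delta(\omega,\sigma),\qquad
\Delta(\omega,\sigma)\coloneqq\log|\Omega|-f(\omega,\sigma)+h(\sigma|\omega).
\]
\end{theorem}

The corresponding law of large numbers is the convergence of sparse random graphs conjectured in \cite{HLS,BBS,Ga}. Our subject is the behaviour away from it. For free energies we obtain the following.

\begin{theorem}\label{thm:F}
Let $U$ be continuous on $\cI(\Omega\times[q])$ and let $Z_U=\sum_{\sigma\in[q]^N}\exp(NU(L_{G,(\omega,\sigma)}))$. Then $N^{-1}\log Z_U$ satisfies an LDP with rate function $x\mapsto\inf\{I(K)\colon\Psi(K)=x\}$, where $\Psi(K)=\max_{K_q}(h+U)$. Moreover,
\[
\lim_{N\to\infty}\frac1N\log\E Z_U^s=
\begin{cases}
\displaystyle\sup_{(\omega,\sigma)}\big\{s\,h(\sigma|\omega)+s\,U(\omega,\sigma)-\Delta(\omega,\sigma)\big\},&s\ge0,\\[3mm]
\displaystyle\sup_{\omega\colon f(\omega)>-\infty}\big\{s\,\Phi(\omega)+f(\omega)-\log|\Omega|\big\},&s<0.
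\end{cases}
\]
Here the suprema are over processes, and $\Phi(\omega)$ is the supremum of $h+U$ over the free extensions of $\omega$.
\end{theorem}

Thus a downward deviation can only be caused by the local statistics of the disorder, whereas an upward deviation can also be caused by a hidden colouring.

All of the above rests on a counting theorem. Call random graphs $G_N\in\cG_N$, defined along some infinite set of even $N$, \emph{tame} if $\P(G_N=G)\le\eee^{CN}/|\cG_N|$ for some constant $C$ and all $G$. Conditioning on events of probability $\eee^{-O(N)}$ preserves tameness. Put
\[
\cN(G,\omega,O)=\#\{\sigma\colon L_{G,(\omega,\sigma)}\in O\}.
\]

\begin{theorem}\label{thm:count}
Let $(\omega,\sigma)$ be a process with law $\mu$ and let $G_N$ be tame. Let $\omega_N$ be random colourings, depending on $G_N$ in any way, such that $L_{G_N,\omega_N}$ converges in probability to the law of $\omega$. Assume that
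\begin{itemize}
\item[(i)] $L_{G_N,(\omega_N,\sigma_N)}\to\mu$ in probability for some random colourings $\sigma_N$, or
\item[(ii)] $(\omega,\sigma)$ is a free extension of $\omega$.
\end{itemize}
Then for every $\eps>0$ and every sufficiently small neighbourhood $O$ of $\mu$, with probability tending to one,
\[
\Big|\frac1N\log\cN(G_N,\omega_N,O)-h(\sigma|\omega)\Big|\le\eps .
\]
\end{theorem}

The closest earlier results are those of Backhausz, Bordenave and Szegedy \cite{BBS} and Shriver \cite{Sh}. They count the colourings of a typical graph under a second moment condition. Theorem~\ref{thm:count} applies to a graph conditioned on an arbitrary event of probability $\eee^{-O(N)}$, which is what lower tails require.

Several ideas are borrowed. Entropy relative to a random past goes back to Kieffer \cite{Ki}; see also \cite{AMR,AP}. The height order is modelled on spatial coupling \cite{KRU}, and the tail field of Lemma~\ref{lem:tail} on the Pinsker algebra. Upgrading a moment bound by concentration is Frieze's device \cite{Fr}.

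Section~2 collects facts on $f$, $h$ and permanents. Theorem~\ref{thm:count} is proved in Section~3, Theorems~\ref{thm:LDP} and~\ref{thm:F} in Section~4, and Theorems~\ref{thm:ER} and~\ref{thm:reg} in Section~5.

\section{Technical Preparations}

In this section $G$ is uniform on $\cG_N$. For a colouring $\sigma$ let $\sigma^{[R]}_v=(\sigma_{v\cdot x})_{x\in B_R}$. Given $\tau\colon[N]\to A^{B_R}$, call an edge $uv$ of $G_i$ \emph{violated} if $\tau_u(x)\ne\tau_v(s_ix)$ for some $x\in B_R\cap s_iB_R$. Put $\sigma_v=\tau_v(o)$. Induction on the length of $x$ shows:
\begin{equation}\label{eq:viol}
\text{if $k$ edges are violated, then $\sigma^{[R]}=\tau$ at all but $2|B_R|k$ vertices.}
\end{equation}
The first lemma is due to Bowen \cite{Bo1,Bo2} for free groups. We include the short proof for our setting. Put
\[
b_R(\sigma|\omega)=(1-d)H(\sigma_{B_R}|\omega)+\frac12\sum_{i}H(\sigma_{E_R^i}|\omega).
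\]

\begin{lemma}\label{lem:f}
\emph{(a)} For every process $X$,
\[
F_{R+1}(X)\le H(X_{B_{R+1}})-\tfrac12\textstyle\sum_iH(X_{E_R^i})\le F_R(X)\le H(X_o).
\]
\emph{(b)} As $O$ shrinks to the law of $X$, both the upper and the lower limit of $N^{-1}\log\E\#\{\sigma\colon L_{G,\sigma}\in O\}$ decrease to $f(X)$.

\noindent\emph{(c)} $f(\omega,\sigma)\le f(\omega)+b_R(\sigma|\omega)$ for every $R$.
\end{lemma}

\begin{proof}
(a) In terms of mutual information, $F_R=H(X_{B_R})-\frac12\sum_i\mathrm I(X_{B_R};X_{s_iB_R})$. The first inequality follows from $E_R^i\subset B_{R+1}\cap s_iB_{R+1}$. The second is $H(X_{B_{R+1}}|X_{B_R})\le\sum_iH(X_{E_R^i}|X_{B_R})$. Finally $F_0\le H(X_o)$.

(b) The \emph{profile} of a colouring consists of the $d$ empirical laws of $(\sigma_v,\sigma_{v\cdot s_i})$. There are polynomially many profiles. By Stirling's formula, the expected number of colourings with a given profile is $\exp(NF_0+O(\log N))$, with $F_0$ evaluated at the profile. Applying this to $\sigma^{[R]}$ gives the upper bound.

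For the lower bound, take profiles on the alphabet $A^{B_R}$ that converge to the laws of $(X^{[R]}_o,X^{[R]}_{s_i})$. They exist: form slightly fewer edges of each kind than prescribed and pair the remaining vertices arbitrarily. The expected number of corresponding colourings $\tau$ is $\eee^{NF_R(X)+o(N)}$, and each has $o(N)$ violated edges. By \eqref{eq:viol} the map $\tau\mapsto\sigma$ is $\eee^{o(N)}$-to-one, and $L_{G,\sigma}\in O$ if $R$ is large.

(c) Apply the upper bound to $(\omega^{[r]},\sigma^{[R]})$. This gives
\[
f(\omega,\sigma)\le F_r(\omega)+(1-d)H(\sigma_{B_R}|\omega_{B_r})+\tfrac12\textstyle\sum_iH(\sigma_{E_R^i}|\omega_{E_r^i}).
\]
Now let $r\to\infty$.
\end{proof}

Restricting the conditioning in \eqref{eq:h} to $B_r$ defines continuous functionals $h_r\downarrow h$. Hence $h$ is upper semicontinuous.

\begin{lemma}\label{lem:ceiling}
Let $(\omega,\sigma)$ have law $\mu\in\cI(\Omega\times A)$.

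\noindent\emph{(a)} $f(\omega,\sigma)\le\log|\Omega|+h(\sigma|\omega)$.

\noindent\emph{(b)} For every $\eps>0$ there is a neighbourhood $O$ of $\mu$ such that
\[
\P\big(\cN(G,\omega',O)>\eee^{N(h(\sigma|\omega)+\eps)}\text{ for some }\omega'\in\Omega^N\big)
\]
is superexponentially small. The same therefore holds for tame graphs.
\end{lemma}

\begin{proof}
(a) Fix $r$ and $\eps$. Let $\chi$ be an independent process with values in $\Z/L\Z=\{0,\dots,L-1\}$, with $\chi_o$ uniform and with independent increments uniform on $\{-a,\dots,a\}$. For connected $B$ and $L>2a$ we have $H(\chi_B)=\log L+(|B|-1)\log(2a+1)$, so $f(\chi)$ is finite. As $L\to\infty$ and then $a\to\infty$, the law of $P=\{x\in B_r\colon\chi_x<\chi_o\}$ converges to that of $\{x\in B_r\colon\phi_x<\phi_o\}$. Fix $a$ and $L$ large.

Given a graph and colourings $\omega',\chi'$, generate $\sigma'$ vertex by vertex in increasing order of $\chi'$. At $v$, use the conditional law of $\sigma_o$ given $(\omega_{B_r},\sigma_P)$, evaluated at the values seen from $v$ and mixed with a small multiple of the uniform law. Whenever $L_{G,(\omega',\sigma',\chi')}$ is close to the law of $(\omega,\sigma,\chi)$, the colouring $\sigma'$ is generated with probability at least $\eee^{-N(h_r+\eps)}$. So there are at most $\eee^{N(h_r+\eps)}$ such $\sigma'$. Summing over $\omega',\chi'$ and using Lemma~\ref{lem:f}(b), we get
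\[
f(\omega,\sigma)+f(\chi)=f(\omega,\sigma,\chi)\le\log|\Omega|+f(\chi)+h_r+\eps .
\]

(b) Write $h_0=h(\sigma|\omega)$ and choose $O$ such that $h\le h_0+\eps/2$ on its closure. If $(\omega,\sigma^1,\dots,\sigma^k)$ is any process whose marginals $(\omega,\sigma^j)$ lie in this closure, then by (a) and subadditivity of entropy its $f$-invariant is at most $\log|\Omega|+k(h_0+\eps/2)$. Lemma~\ref{lem:f}(b) and compactness give
\[
\E\sum_{\omega'}\cN(G,\omega',O)^k\le|\Omega|^N\eee^{Nk(h_0+\eps/2)+o(N)} .
\]
Apply Markov's inequality, and note that $k$ is arbitrary.
\end{proof}

\begin{lemma}\label{lem:tail}
For every process $(\omega,\sigma)$ there is a translation invariant $\sigma$-field $\cT$ on $(\Omega\times A)^\T$, with respect to which $\omega$ is measurable, such that for all $R$
\[
(1-d)H(\sigma_{B_R}|\cT)+\frac12\sum_iH(\sigma_{E_R^i}|\cT)\ge h(\sigma|\omega).
\]
\end{lemma}

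\begin{proof}
Let $\cT(\phi)$ be the intersection over $y\in\R$ of the $\sigma$-fields generated by $\omega$ and $(\sigma_x)_{\phi_x<y}$. It does not change when a bounded function is added to $\phi$, in particular when finitely many increments are altered. By Kolmogorov's zero-one law, the $L^2$-valued map $\phi\mapsto\E[Y|\cT(\phi)]$ is almost surely constant for each cylinder function $Y$. So $\cT(\phi)$ almost surely equals a fixed $\sigma$-field $\cT$ up to null sets. It is invariant because the law of the increments is.

For finite $B\subset\T$ let $u_B(\phi)=H(\sigma_B|\omega,(\sigma_x)_{\phi_x<0})$, which is nondecreasing in $\phi$. Let $\lambda$ be the measure on height functions under which $\phi_o$ has Lebesgue measure and the increments are as before. It is invariant under translations of $\T$. For $S\subset\T$ and $\eps>0$ put
\[
a_B(S)=\frac1\eps\int\big(u_B(\phi+\eps1_S)-u_B(\phi)\big)\,\lambda(\dd\phi).
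\]
We need four properties.

First, $a_B(\T)=H(\sigma_B|\cT)$. Indeed, for fixed increments $u_B$ increases from $0$ to $H(\sigma_B|\cT)$ as $\phi_o$ runs through $\R$. By monotonicity, for any $S$ and any fixed increments, the integral over $\phi_o$ in $a_B(S)$, divided by $\eps$, lies in $[0,H(\sigma_B)]$.

Second, split $\T$ into $\{o\}$ and the $d$ branches at $o$. If $S,S'$ are disjoint unions of these pieces, then
\[
a_B(S\cup S')=a_B(S)+a_B(S')+O_B(\eps).
\]
Indeed, $a_B(S\cup S')-a_B(S)$ is $a_B(S')$ computed with $\phi+\eps1_S$ in place of $\phi$. This shift changes the law of the increments by at most $d\eps$ in total variation.

Third, $a_B(S)\le a_{B'}(S)$ for $B\subset B'$, because $u_{B'}-u_B$ is again a conditional entropy and is nondecreasing in $\phi$.

Fourth, only $\phi_o\in[-\eps,0)$ contributes to $a_{\{o\}}(\{o\})$, so
\[
a_{\{o\}}(\{o\})=\frac1\eps\int_0^\eps\E_\phi H\big(\sigma_o\,\big|\,\omega,(\sigma_x)_{x\ne o,\ \phi_x<\phi_o+y}\big)\,\dd y=h(\sigma|\omega)+O(\eps),
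\]
by the same total variation bound.

Let $B=B_R$ and let $S_i$ be the side of the edge $\{o,s_i\}$ containing $o$. The other side is $s_iS_i$. Up to errors $O_R(\eps)$,
\begin{align*}
\frac12\sum_ia_{E_R^i}(\T)&\ge\frac12\sum_i\big(a_B(S_i)+a_{s_iB}(s_iS_i)\big)=\sum_ia_B(S_i)\\
&=(d-1)a_B(\T)+a_B(\{o\})\ge(d-1)a_B(\T)+h(\sigma|\omega).
\end{align*}
Let $\eps\to0$.
\end{proof}

The last lemma concerns weighted random bijections. Let $S$ be a finite set and $\psi\colon S^2\to[\eee^{-\beta},1]$. For laws $\alpha,\alpha'$ on $S$ put
\[
w(\alpha,\alpha')=\max_\gamma\Big\{\int\log\psi\,\dd\gamma-\mathrm{KL}(\gamma\,\|\,\alpha\otimes\alpha')\Big\},
\]
where $\gamma$ runs over the couplings of $\alpha$ and $\alpha'$. The function $w$ is continuous.

By Sinkhorn's theorem \cite{Si}, a positive matrix can be given prescribed marginals by rescaling its rows and columns. If the ratios of its entries are bounded, the equations for the marginals show that the scaling factors for a doubly stochastic target have bounded ratios as well.

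\begin{lemma}\label{lem:perm}
Let $W,W'$ be disjoint sets of size $m$, and let $Q$ be a doubly stochastic $W\times W'$ matrix with entries in $[1/(Tm),T/m]$. Let $\pi\colon W\to W'$ be a random bijection with law proportional to $\prod_uQ(u,\pi(u))$. For $\tau\colon W\cup W'\to S$ put
\[
D(Q,\tau)=\sum_u\Big\|\sum_vQ(u,v)\delta_{\tau_v}-\alpha'\Big\|_1+\sum_v\Big\|\sum_uQ(u,v)\delta_{\tau_u}-\alpha\Big\|_1 .
\]
Then, with $C=C(T,\beta)$,
\[
\Big|\log\E\prod_u\psi(\tau_u,\tau_{\pi(u)})-m\,w(\alpha,\alpha')\Big|\le C\big(D(Q,\tau)+\log(2m)\big).
\]
\end{lemma}

\begin{proof}
Every doubly stochastic matrix $B$ with entries at most $T'/m$ satisfies
\begin{equation}\label{eq:per}
\log\per B=-m+O_{T'}(\log(2m)).
\end{equation}
The lower bound is the Egorychev--Falikman inequality $\per B\ge m!/m^m$. For the upper bound we may assume $b=\lfloor m/T'\rfloor\ge1$. Each row is a mixture of uniform laws on $b$-element sets. Multilinearity and Br\`egman's inequality give $\per B\le((b!)^{1/b}/b)^m$. Both inequalities can be found in \cite{LW}.

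Choose positive functions $x,y$ on $S$ such that $\kappa(a,b)=\psi(a,b)x(a)y(b)$ satisfies $\int\kappa(a,\cdot)\,\dd\alpha'=\int\kappa(\cdot,b)\,\dd\alpha=1$ for all $a,b$. If $\int y\,\dd\alpha'=1$, these equations give $|\log x|,|\log y|\le\beta$. The maximizing coupling has density $\kappa$, so $w=-\int\log x\,\dd\alpha-\int\log y\,\dd\alpha'$.

Put $Q'(u,v)=Q(u,v)\kappa(\tau_u,\tau_v)$ and $D=D(Q,\tau)$. The logarithm of the expectation equals
\[
\log\frac{\per Q'}{\per Q}-\sum_u\log x(\tau_u)-\sum_v\log y(\tau_v)=\log\frac{\per Q'}{\per Q}+mw+O(D).
\]
The row and column sums of $Q'$ differ from $1$ by $O(D)$ in total. Write $Q'(u,v)=\eee^{r_u+r'_v}B(u,v)$ with $B$ doubly stochastic and $r,r'$ bounded, and put $z=\sum_ur_u+\sum_vr'_v$. From $\eee^t\ge1+t$ we get
\[
m+O(D)=\sum_{u,v}Q'(u,v)\ge m+z,\qquad m=\sum_{u,v}B(u,v)\ge m-z-O(D).
\]
Hence $z=O(D)$. Since $\per Q'=\eee^z\per B$, the claim follows from \eqref{eq:per}.
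\end{proof}

\section{Proof of Theorem \ref{thm:count}}

\subsection{Method of proof}
The upper bound is Lemma~\ref{lem:ceiling}(b). For the lower bound, say that a process $(\omega,\sigma)$ is \emph{exact at level} $\bar h$ if
\[
h(\sigma|\omega)\le\bar h\le b_R(\sigma|\omega)\qquad\text{for all }R.
\]
In that case $\ell$ copies of $\sigma$, conditionally independent given $\omega$, form a process that is exact at level $\ell\bar h$.

\begin{proposition}\label{prop:main}
Let $G_N$ and $\omega_N$ be as in Theorem~\ref{thm:count}, and let $(\omega,\sigma)$ be exact at level $\bar h$. For every neighbourhood $O$ of its law and every $\eps>0$, we have $\cN(G_N,\omega_N,O)\ge\eee^{N(\bar h-\eps)}$ with probability tending to one.
\end{proposition}

Suppose first that the graph is uniform given the local patterns of $\omega_N$. Then the expected number of colourings is at least about $\eee^{N\bar h}$. By Lemma~\ref{lem:ceiling} it is almost never larger, and concentration turns the expectation into a typical value.

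A tame graph may contain further hidden structure. We approximate it by a graph built in boundedly many rounds, in each of which the edges are drawn independently with weights depending on the past. A colouring that is uncorrelated with these weights fares as well under them as under uniform weights. Such colourings exist because a bounded matrix cannot be correlated with many nearly independent colourings. For this reason the induction over the rounds treats all exact processes at once.

\subsection{Approximation of the graph}
After conditioning on events of probability tending to one, we may assume that $L_{G_N,\omega_N}$ converges uniformly. Fix a radius $\rho$.

A \emph{port} is a pair $(v,i)$. It is a \emph{left} port if $v<v\cdot s_i$ in $G_N$, and a \emph{right} port otherwise. Let $\theta_v$ consist of $(\omega_N^{[\rho+1]})_v$ and the sides of the $d$ ports at $v$. The \emph{type} of a left port $(v,i)$ consists of $i$ and the restriction of $(\omega_N^{[\rho+1]})_v$ to $E_\rho^i$. A right port has the type of its partner, which can also be read off from $\theta$. Let $m_t$ be the number of left ports of type $t$, and let $M=dN/2$.

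The graph $G_N$ is encoded by a type-preserving bijection $\pi$ from left to right ports. Every type-preserving bijection encodes an element of $\cG_N$. By \eqref{eq:viol}, $\omega_N^{[\rho]}$ is the same in all of these graphs.

For $N\ge N_0(\rho)$ we have
\begin{equation}\label{eq:KL}
\E\sum_tm_t\log m_t-H(\pi|\theta)\le C_1N,\qquad\text{with $C_1$ independent of $\rho$.}
\end{equation}
To see this, note that $H(\pi|\theta)\ge H(G_N)-H(\theta)$ and, with implied constants independent of $\rho$,
\begin{gather*}
H(G_N)\ge M\log N-O(N),\qquad H(\theta)\le NH(\omega_{B_{\rho+1}})+O(N),\\
\sum_tm_t\log m_t\le M\log N-\frac N2\sum_iH(\omega_{E_\rho^i})+O(N).
\end{gather*}
The first bound is tameness, and the second follows by counting sequences with a given empirical law. The third holds because conditioning on the side of a port lowers the entropy of its pattern by at most $\log2$. Lemma~\ref{lem:f}(a) now gives \eqref{eq:KL}.

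Order the left ports uniformly at random as $u_1,\dots,u_M$. Given $\delta>0$ and an integer $n$, let $j_k=\lfloor k(1-\delta)M/n\rfloor$. Round $k\in\{1,\dots,n\}$ consists of the ports $u_j$ with $j_{k-1}<j\le j_k$. Each of them will \emph{propose} a right port of its own type. Let $\cF_k$ be generated by $\theta$, the order, and the values of $\pi$ and the proposals in the first $k$ rounds. Put $\cF_{-1}=\cF_0$.

\begin{lemma}\label{lem:rounds}
For every $\eta>0$ there are $\delta,n,T$, independent of $\rho$, such that for large $N$ the proposals can be constructed with the following properties.
\begin{itemize}
\item[(a)] Given $\cF_{k-1}$, the proposals of round $k$ are independent. A port of type $t$ proposes each right port of type $t$ with probability in $[1/(Tm_t),T/m_t]$.
\item[(b)] The expected number of left ports $u$ that do not propose $\pi(u)$ is at most $\eta N$.
\end{itemize}
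\end{lemma}

\begin{proof}
Write $m(u)=m_t$ if $u$ has type $t$, and put
\[
I_j=\E\log m(u_{j+1})-H\big(\pi(u_{j+1})\,\big|\,\theta,\text{order},\pi(u_1),\dots,\pi(u_j)\big)\ge0 .
\]
By symmetry, $u_{j+1}$ may be replaced here by any later port. Hence $I_j$ is nondecreasing. By \eqref{eq:KL} we have $\sum_jI_j\le C_1N$, so $I_{j_n}\le C_2\coloneqq C_1/\delta$.

For $u$ in round $k$, let $p_u$ be the law of $\pi(u)$ given $\theta$, the order and the values of $\pi$ in earlier rounds. The expected relative entropy of the joint conditional law in round $k$ with respect to $\bigotimes_up_u$ is $\sum_{j_{k-1}\le j<j_k}(I_j-I_{j_{k-1}})$. The sum over $k$ is at most $(M/n+1)C_2$.

Marton's inequality \cite{Ma} says that a law with relative entropy $x$ with respect to a product of $b$ factors can be coupled with that product so that the expected number of differing coordinates is at most $\sqrt{bx/2}$. So we can couple $\pi$, round by round, with independent samples from the $p_u$. By Cauchy--Schwarz, the expected total number of differences is at most $\sqrt{M(M/n+1)C_2}$.

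Since $\E\sum_vp_u(v)\log(m(u)p_u(v))\le C_2$, the expected $p_u$-mass of $\{v\colon p_u(v)>T_0/m(u)\}$ is at most $(C_2+1)/\log T_0$. Replace $p_u$ by $(1-\delta)\min(p_u,T_0/m(u))$ plus the multiple of the uniform law that restores total mass one. Modify the samples independently by optimal couplings. This changes an expected fraction at most $\delta+(C_2+1)/\log T_0$ of them.

All couplings use fresh randomness, so the proposals do not affect the conditional law of $\pi$ in later rounds. Choose $\delta$ small, and then $n$ and $T_0$ large.
\end{proof}

A proposal is \emph{accepted} if its target was not matched in an earlier round and is proposed by no other port in its own round. Let $G^k$, $0\le k\le n$, consist of the edges accepted in the first $k$ rounds, completed within each type by an independent uniform bijection between the remaining ports. Each wrong proposal causes at most one correct proposal to be rejected. Hence
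\begin{equation}\label{eq:dist}
\E\#\{\text{edges of $G_N$ not in $G^n$}\}\le2\eta N .
\end{equation}
Each $G^k$ is tame for fixed $\rho$. Indeed, summing over the set of accepted ports gives $\P(G^k=G|\cF_0)\le(2T)^M/\prod_tm_t!$, and the number of types is bounded.

\subsection{From expectations to typical values}
Fix $\eta$, and with it $\delta,n,T$. We say that an event holds \emph{eventually} if its probability tends to one as $N\to\infty$ and then $\rho\to\infty$.

Let $(\omega,\sigma)$ be exact at level $\bar h$. Given $R$, put $S=A^{B_R}$. Let $\alpha_v$ be the conditional law of $\sigma_{B_R}$ given $\omega_{B_\rho}=(\omega_N^{[\rho]})_v$, taken to be uniform if this pattern has probability zero. Define
\[
\cS(R,\eps)=\Big\{\tau\in S^N\colon\sum_{\vartheta}\Big\|\sum_{v\colon\theta_v=\vartheta}(\delta_{\tau_v}-\alpha_v)\Big\|_1\le\eps N\Big\},
\]
and for a graph $G$
\[
\cN_G(R,\eps)=\#\{\sigma\colon\sigma^{[R]}\in\cS(R,\eps)\},\qquad
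Y_G(R,\eps)=\sum_{\tau\in\cS(R,\eps)}\eee^{-\beta\,\#\{\text{violated edges}\}} .
\]
The count $\cN_G(R,\eps)$ decreases in $R$ and increases in $\eps$. We choose $\beta=\beta(R,\eps)$, independent of $\rho$, so large that
\begin{equation}\label{eq:soft}
\cN_G(R,\eps)\le Y_G(R,\eps)\le\eee^{\eps N}\cN_G(R,2\eps)+\eee^{-N}.
\end{equation}
This is possible because the $\tau$ with more than $N(1+\log|S|)/\beta$ violated edges contribute at most $\eee^{-N}$, and \eqref{eq:viol} applies to the others. Replacing one edge changes $\log Y_G$ by at most $\beta$. Throughout, $\eps$ is small.

If $R'$ is large, $\eps'$ is small and $\rho\ge R'$, the colourings counted by $\cN_{G^k}(R',\eps')$ have empirical measures close to the law of $(\omega,\sigma)$. So by Lemma~\ref{lem:ceiling}(b), for every $\eps_1>0$ and all such $R',\eps',\rho$,
\begin{equation}\label{eq:ceil}
\P\big(\cN_{G^k}(R',\eps')>\eee^{N(\bar h+\eps_1)}\big)\quad\text{is superexponentially small.}
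\end{equation}
Consider the following two statements. Each is asserted for all processes that extend the given $\omega$ and are exact at some level $\bar h$, and for all $R$ and $\eps$.
\begin{itemize}
\item[$(\mathrm A_k)$] Eventually $\E[\cN_{G^k}(R,\eps)\,|\,\cF_{k-1}]\ge\eee^{N(\bar h-\eps)}$.
\item[$(\mathrm B_k)$] Eventually $\cN_{G^k}(R,\eps)\ge\eee^{N(\bar h-\eps)}$.
\end{itemize}

\begin{lemma}\label{lem:AB}
$(\mathrm A_k)$ implies $(\mathrm B_k)$.
\end{lemma}

\begin{proof}
Given $\cF_{k-1}$, expose the proposals of round $k$ and then the completion, one port at a time. Changing one proposal changes a bounded number of accepted edges. The uniform completions of two partial bijections that differ by one edge can be coupled, by a transposition, to differ in at most two edges. So Azuma's inequality gives, for $Y=Y_{G^k}(R,\eps)$ and $C=C(d)$,
\begin{equation}\label{eq:azuma}
\P\big(|\log Y-\E[\log Y|\cF_{k-1}]|\ge xN\,\big|\,\cF_{k-1}\big)\le2\eee^{-Nx^2/(C\beta^2)}.
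\end{equation}
Take $\eps_1$ much smaller than $\eps^2/(C\beta^2)$, and take $R'\ge R$ and $\eps'\le\min(\eps,\eps_1)$ as in \eqref{eq:ceil}. Since $\cN\le|A|^N$, the exceptional event in \eqref{eq:ceil} eventually contributes at most $\eee^{-N}$ to the conditional expectation in $(\mathrm A_k)$. Hence eventually
\[
\P\big(\cN_{G^k}(R',\eps')\ge\eee^{N(\bar h-2\eps_1)}\,\big|\,\cF_{k-1}\big)\ge\eee^{-3\eps_1N}.
\]
On this event $\log Y\ge N(\bar h-2\eps_1)$. Using \eqref{eq:azuma} twice, we find that eventually $\log Y\ge N(\bar h-\eps)$. By \eqref{eq:soft} this gives $(\mathrm B_k)$ with $3\eps$ in place of $\eps$.
\end{proof}

\subsection{Induction over the rounds}
We apply Lemma~\ref{lem:perm} within each type $t$, with $\psi=\eee^{-\beta}$ on violated pairs and $\psi=1$ otherwise. A port carries the value of $\tau$ at its vertex. The law $\alpha_v$ is the same for all left ports of type $t$, and also for all right ports of type $t$. We take these two laws as $\alpha$ and $\alpha'$, and write $w_t=w(\alpha,\alpha')$.

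\begin{lemma}\label{lem:base}
$(\mathrm A_0)$ holds.
\end{lemma}

\begin{proof}
Consider the $\tau$ whose counts on each level set of $\theta$ are within $1$ of those prescribed by $\alpha$. For fixed $\rho$ there are $\exp(\sum_vH(\alpha_v)+O(\log N))$ of them. They lie in $\cS(R,\eps)$ and have $D=O(1)$ for the constant matrices. By Lemma~\ref{lem:perm},
\[
\frac1N\log\E[Y_{G^0}(R,\eps)|\cF_0]\ge\frac1N\sum_vH(\alpha_v)+\frac1N\sum_tm_tw_t-o(1).
\]
Let $N\to\infty$ and then $\rho\to\infty$. By martingale convergence the right side tends to
\[
H(\sigma_{B_R}|\omega)+\frac12\sum_i\E\,w^{(i)}(\alpha^\infty_o,\alpha^\infty_{s_i}).
\]
Here $\alpha^\infty_x$ is the law of $\sigma^{[R]}_x$ given $\omega$, and $w^{(i)}$ is the function $w$ for edges of the $i$-th matching. The joint law of $(\sigma^{[R]}_o,\sigma^{[R]}_{s_i})$ given $\omega$ is a coupling without violations. So the limit is at least
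\[
H(\sigma_{B_R}|\omega)-\frac12\sum_i\mathrm I(\sigma_{B_R};\sigma_{s_iB_R}|\omega)=b_R(\sigma|\omega)\ge\bar h .
\]
Conclude by \eqref{eq:soft}.
\end{proof}

\begin{lemma}\label{lem:step}
$(\mathrm B_{k-1})$ implies $(\mathrm A_k)$ for $1\le k\le n$.
\end{lemma}

\begin{proof}
Let $\cF'$ be generated by $\cF_{k-1}$ and the following data from round $k$: the set of accepted left ports, the set of their targets, and the rejected proposals. Given $\cF'$, every type-preserving bijection between these two sets is possible, with probability proportional to the product of the proposal probabilities.

So, given $\cF'$, each of $G^{k-1}$ and $G^k$ consists of the edges accepted before round $k$ together with independent random bijections. There is one per type for $G^{k-1}$ and at most two per type for $G^k$. After Sinkhorn scaling, each has the form required in Lemma~\ref{lem:perm}, with a constant $T_1=T_1(T)$. Let $D(\tau)$ be the sum of $D(Q,\tau)$ over all these matrices. In each type both graphs add the same number of edges, so the terms $mw_t$ cancel. Thus for each $\tau$, the conditional expectations of its weights in $Y_{G^{k-1}}(R,\eps)$ and $Y_{G^k}(R,\eps)$ differ by a factor at most $\exp(C_3D(\tau)+O(\log N))$, where $C_3=C_3(T,\beta)$. Call $\tau$ \emph{balanced} if $C_3D(\tau)\le\eps N$.

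To find balanced colourings, apply $(\mathrm B_{k-1})$ to $\ell$ conditionally independent copies of $\sigma$, with parameters $R'\ge R$ and $\eps'\le\eps/2$. Let $(\sigma^1,\dots,\sigma^\ell)$ be a tuple counted there, and let $\tau^j=(\sigma^j)^{[R]}$, computed in $G^{k-1}$. For $a\in S$ put $\zeta^j(v)=1\{\tau^j_v=a\}-\alpha_v(a)$. Let $W$ run over the sets consisting of all left ports, or all right ports, of one type. Put $\Gamma^W_{jl}=\sum_{v\in W}\zeta^j(v)\zeta^l(v)$.

The vertices of each $W$ form a union of level sets of $\theta$. As $\rho\to\infty$, the expected total variation distance between the law of the $\ell$ copies on $B_R$ given $\omega_{B_\rho}$ and the product of its marginals tends to zero. Hence, if $\eps'$ is small in terms of $\ell$, and $\rho$ and $N$ are large,
\[
\sum_W\sum_{j\ne l}|\Gamma^W_{jl}|\le N .
\]
Bounding the largest eigenvalue of the Gram matrix $\Gamma^W$, we get for every vector $z\in\R^W$
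\[
\sum_{j=1}^\ell\langle z,\zeta^j\rangle^2\le\|z\|_2^2\Big(|W|+\sum_{j\ne l}|\Gamma^W_{jl}|\Big).
\]
Apply this to the rows and columns of our matrices, extended by zero. The squared entries of each matrix sum to at most $T_1$, and there are at most $2dN$ rows and columns in all. Summing over them and over $a$, and using Cauchy--Schwarz, we obtain
\[
\sum_{j=1}^\ell D(\tau^j)\le C(d,|S|,T_1)\sqrt\ell\,N .
\]
We can therefore fix $\ell$, independent of $\rho$, so that every counted tuple has a balanced component.

Take $R',\eps'$ also so that \eqref{eq:ceil} holds for $G^{k-1}$ with $\eps_1=\eps/\ell$. Every component of a counted tuple is counted by $\cN_{G^{k-1}}(R',\eps')$. So eventually the number of balanced $\tau\in\cS(R,\eps)$ with no violated edge in $G^{k-1}$ is at least
\[
\frac{\eee^{N(\ell\bar h-\eps')}}{\ell\,\eee^{N(\ell-1)(\bar h+\eps/\ell)}}\ge\eee^{N(\bar h-2\eps)} .
\]
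Eventually the conditional expectation of this number given $\cF'$ is at least half the right side. Comparing the weights of the balanced $\tau$ gives $\E[Y_{G^k}(R,\eps)|\cF']\ge\eee^{N(\bar h-4\eps)}$ eventually. Conditioning on $\cF_{k-1}$ instead loses at most another factor $2$, and \eqref{eq:soft} yields $(\mathrm A_k)$ with $6\eps$ in place of $\eps$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:count}}
We first prove Proposition~\ref{prop:main}. Choose $R$ large and $\eps$ small, so that for $\rho\ge R$ the colourings counted by $\cN_{G_N}(R,2\eps)$ have empirical measures in $O$. Lemmas~\ref{lem:AB}--\ref{lem:step} give $(\mathrm B_n)$. By \eqref{eq:dist}, with probability at least $1-2\eta\beta/\eps$,
\[
Y_{G_N}(R,\eps)\ge\eee^{-\eps N}Y_{G^n}(R,\eps).
\]
Together with \eqref{eq:soft} this gives
\[
\limsup_{N\to\infty}\P\big(\cN(G_N,\omega_N,O)<\eee^{N(\bar h-4\eps)}\big)\le2\eta\beta/\eps .
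\]
Since $\beta$ does not depend on $\eta$, we may let $\eta\to0$. The proposition follows.

In case (ii) of Theorem~\ref{thm:count}, Lemma~\ref{lem:f}(c) shows that $(\omega,\sigma)$ is exact at level $h(\sigma|\omega)$, so the proposition applies.

In case (i), let $\sigma'$ be a copy of $\sigma$ that is conditionally independent of $\sigma$ given the $\sigma$-field $\cT$ of Lemma~\ref{lem:tail}. Then $(\omega,\sigma')$ has law $\mu$, and by that lemma
\[
h(\sigma'|\omega,\sigma)\le h(\sigma|\omega)\le b_R(\sigma'|\omega,\sigma)\qquad\text{for all }R.
\]
Apply the proposition with $(\omega_N,\sigma_N)$ in place of $\omega_N$ and with $\bar h=h(\sigma|\omega)$. \hfill$\Box$

\section{Proof of Theorem \ref{thm:LDP} and Theorem \ref{thm:F}}

We use the following consequence of compactness several times. Suppose that we are given random elements of a compact metric space and events of probability at least $\eee^{-aN-o(N)}$. Then along a subsequence there are subevents, obeying the same bound, on which the random elements converge uniformly to a deterministic point.

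\begin{lemma}\label{lem:upper}
Let $a<\infty$. If $\limsup N^{-1}\log\P(\cK\in V)\ge-a$ for every neighbourhood $V$ of $K$, then $I(K)\le a$.
\end{lemma}

\begin{proof}
Along a subsequence, condition on events of probability at least $\eee^{-aN-o(N)}$ on which $\cK\to K$. The conditioned graphs are tame. Properties (K1) and (K2) hold for every finite graph and pass to the limit. Property (K3) follows from Theorem~\ref{thm:count}(ii).

Let $(\omega,\sigma)\in K$ and let $O$ be a small neighbourhood of its law. By Theorem~\ref{thm:count}(i), the unconditional expectation of $\cN(G,\omega,O)$ is at least $\eee^{N(h(\sigma|\omega)-a-\eps)}$. Lemma~\ref{lem:f}(b) gives $f(\omega,\sigma)-\log|\Omega|\ge h(\sigma|\omega)-a$.
\end{proof}

For the lower bound we plant a colouring. Let $(\omega,\sigma)$ have law $\nu\in\cI(\Omega\times[p])$ with $f(\nu)>-\infty$. By Lemma~\ref{lem:f}(b) there are neighbourhoods $O_N$ shrinking to $\nu$ such that the number of triples $(G,\omega,\sigma)$ with empirical measure in $O_N$ is $|\cG_N|\eee^{Nf(\nu)+o(N)}$. Let $\P^\nu$ be the uniform law on these triples. Under $\P^\nu$ the graph is tame. Call $K$ a \emph{limit type} of $\nu$ if $\limsup\P^\nu(\cK\in V)>0$ for all neighbourhoods $V$ of $K$. By compactness, limit types exist, and $\P^\nu(\cK\in V)\to1$ for every open set $V$ containing all of them.

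\begin{lemma}\label{lem:plant}
\emph{(a)} An event for $(G,\omega)$ with $\P^\nu$-probability $\eee^{-o(N)}$ has probability at least $\eee^{-N\Delta(\nu)-o(N)}$ under the uniform law.

\noindent\emph{(b)} If $K$ is a limit type of $\nu$, then $\nu\in K$ and $I(K)\le\Delta(\nu)$. Every member of $K$ is the marginal $(\omega,\sigma')$ of a free extension $(\omega,\sigma,\sigma')$ of $(\omega,\sigma)$.
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:ceiling}(b), outside a superexponentially small set each pair $(G,\omega)$ occurs in at most $\eee^{N(h(\sigma|\omega)+\eps)}$ triples.

(b) Clearly $\nu\in K$. The bound on $I(K)$ follows from (a) and Lemma~\ref{lem:upper}. Given a member of $K$, there is a subsequence on which, with $\P^\nu$-probability $\eee^{-o(N)}$, a further colouring exists such that the joint empirical measure converges to the law of a process $(\omega,\sigma,\sigma')$ with the required marginal. Condition on this event and apply Theorem~\ref{thm:count}(i), with the first two colourings in the role of $\omega_N$. We obtain at least $|\cG_N|\exp(N(f(\nu)+h(\sigma'|\omega,\sigma)-\eps))$ quadruples with empirical measure near that law. By Lemma~\ref{lem:f}(b) the extension is free.
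\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LDP}]
Let $I(K)<\infty$. Let $V$ be the set of $K'$ such that $K'_q$ is at Hausdorff distance less than $\eps$ from $K_q$ for all $q\le q_0$. Choose finite $\eps/2$-nets in these $K_q$. By (K2) there is $\nu\in K$ of which all the net points are marginals.

Let $K'$ be a limit type of $\nu$. By Lemma~\ref{lem:plant}(b) it is admissible and contains $\nu$, so it contains the nets. By the same lemma and (K3) for $K$, we have $K'_q\subset K_q$ for all $q$. Thus $K'\in V$. It follows that $\P^\nu(\cK\in V)\to1$, and Lemma~\ref{lem:plant}(a) gives
\[
\liminf_{N\to\infty}\frac1N\log\P(\cK\in V)\ge-\Delta(\nu)\ge-I(K).
\]
Together with Lemma~\ref{lem:upper}, this shows for every $K$ that the upper and lower exponential rates of $\P(\cK\in V)$ both tend to $-I(K)$ as $V$ shrinks to $K$. On a compact space this implies the LDP \cite[Theorem 4.1.11]{DZ}.
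\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:F}]
Write $X_N=N^{-1}\log Z_U$. For tame graphs,
\begin{equation}\label{eq:cont}
\cK\to K\text{ in probability}\quad\Longrightarrow\quad X_N\to\Psi(K)\text{ in probability}.
\end{equation}
For the upper bound, cover $K_q$ by finitely many small neighbourhoods as in Lemma~\ref{lem:ceiling}(b). For the lower bound, apply Theorem~\ref{thm:count}(i) to a maximizer of $h+U$ on $K_q$.

If $I(K)<\infty$, condition on $\cK\in V_N$, where $V_N$ shrinks slowly to $K$. By \eqref{eq:cont},
\[
\P(|X_N-\Psi(K)|<\eps)\ge\eee^{-NI(K)-o(N)}.
\]
Conversely, suppose that $\limsup N^{-1}\log\P(|X_N-x|<\eps)\ge-a$ for all $\eps$. Along a subsequence there are events of probability at least $\eee^{-aN-o(N)}$ on which $X_N\to x$ and $\cK$ converges to some $K$. Then $I(K)\le a$, and $\Psi(K)=x$ by \eqref{eq:cont}. As $X_N$ is bounded, this proves the LDP. It also shows that the infimum in the rate function is attained when it is finite.

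By Varadhan's lemma, $N^{-1}\log\E Z_U^s$ converges to $\sup_K\{s\Psi(K)-I(K)\}$. For $s\ge0$ this is at most the stated supremum, since $I(K)\ge\Delta$ on $K$. It is at least that supremum by Lemma~\ref{lem:plant}(b).

Let $s<0$. If $I(K)<\infty$, then $K_1$ consists of a single process $\omega$ by (K2). We have $I(K)\ge\log|\Omega|-f(\omega)$, and $\Psi(K)\ge\Phi(\omega)$ by (K3). Conversely, for a limit type of a given $\omega$ with $f(\omega)>-\infty$, Lemma~\ref{lem:plant}(b) with $p=1$ gives the reverse of both inequalities.
\end{proof}

\section{Proof of Theorem \ref{thm:ER} and Theorem \ref{thm:reg}}

We obtain the Erd\H{o}s--R\'enyi graph by percolation. Let $m$ be a large integer, $d=\lfloor cm\rfloor$ and $\Omega=(\Z/m\Z)^d$. Call an edge $uv$ of $G_i$ \emph{open} if $\omega_u(i)+\omega_v(i)=0$, and let $\Gamma_m$ be the multigraph of open edges. It is a union of $d$ independent matchings. The $i$-th has a $\mathrm{Bin}(N/2,1/m)$ size $k_i$ and is uniform given its size. Moreover $Z(\Gamma_m)=Z_U$ for a continuous $U$, so Theorem~\ref{thm:F} applies to it.

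\begin{lemma}\label{lem:couple}
For even $N$ and $p=(c+o(1))/N$, the graphs $\Gamma_m$ and $G(N,p)$ can be coupled so that the number $D$ of edges in which they differ satisfies, for all $\lambda>0$,
\[
\lim_{m\to\infty}\limsup_{N\to\infty}\frac1N\log\E\eee^{\lambda D}=0 .
\]
\end{lemma}

\begin{proof}
For each $i\le d$ take a sequence of independent uniform pairs of vertices. Build the $i$-th matching by keeping each pair that is disjoint from those already kept, until $k_i$ have been kept. Build $G(N,p)$ from the first $k_i'$ pairs of each sequence, erasing repetitions. Here the $k_i'$ are independent Poisson variables with mean $-d^{-1}\binom N2\log(1-p)$. Then
\[
D\le\sum_i|k_i-k_i'|+2D_1+D_2,
\]
where $D_1$ counts the rejections among the first $k_i$ pairs, summed over $i$, and $D_2$ counts the repetitions.

Each $k_i'$ is a sum of $N/2$ Poisson variables with mean $1/m+O(m^{-2})+o(1)$. Coupling them optimally with Bernoulli variables gives $\E\exp(\lambda\sum_i|k_i-k_i'|)\le\eee^{C_\lambda N/m}$ for large $N$.

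Suppose that $\max_ik_i\le\delta N$ and $\sum_i(k_i+k_i')\le LN$. Then each pair is rejected with conditional probability at most $4\delta$, and is a repetition with conditional probability $O(L/N)$. So the conditional exponential moments of $D_1$ and $D_2$ are at most $\eee^{C_\lambda\delta LN+O(1)}$. For any $a$ we can choose $L$ such that, for every $\delta$ and all large $m$, the supposition fails with probability at most $\eee^{-aN}$. Finally, $D\le\sum_i(k_i+k_i')$ has exponential moments at most $\eee^{C_\lambda N}$, uniformly in $m$. H\"older's inequality completes the proof, on choosing first $a$, then $\delta$, then $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ER}]
Deleting a vertex changes $\log Z$ by at most $\|J\|_\infty$ times its degree plus $o(N)$, so we may assume that $N$ is even. We have $|\log Z(G_N)-\log Z(\Gamma_m)|\le\|J\|_\infty D$. By Lemma~\ref{lem:couple}, the sequences $N^{-1}\log Z(\Gamma_m)$ are exponentially good approximations of $N^{-1}\log Z(G_N)$. Each satisfies an LDP, so the latter satisfies a weak LDP \cite[Theorem 4.2.16]{DZ}. Since $|\log Z(G_N)|\le C(N+|E(G_N)|)$, it is exponentially tight. Hence the full LDP holds with a good rate function.

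The same bound gives the moment condition in Varadhan's lemma, so $\Lambda$ exists and is finite. It is convex and hence continuous. H\"older's inequality and Lemma~\ref{lem:couple} then show that $\Lambda(s)$ is the limit, as $m\to\infty$, of the expressions in Theorem~\ref{thm:F}.

Finally, let $Z_\beta$ be the partition function for $\beta J$ and $\beta g$. Then
\begin{equation}\label{eq:ground}
0\le\beta^{-1}\log Z_\beta(G)-\max_\sigma(-H_G(\sigma))\le\beta^{-1}N\log|A|.
\end{equation}
A second use of exponentially good approximations gives the claim for the ground state.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Take $|\Omega|=1$, and let $\Phi$ be the supremum of $h+U$ over the processes with $f\ge h$, where $U$ corresponds to \eqref{eq:Z}. If $I(K)=0$, then $K$ consists exactly of these processes, by (K3) and the definition of $I$. So Theorem~\ref{thm:F} gives $N^{-1}\log Z\to\Phi$ in probability on $\cG_N$. A uniform element of $\cG_N$ is simple with probability bounded away from zero. Conditioned on being simple, it is contiguous to the uniform $d$-regular graph \cite{Ja,MRRW}. This proves the first assertion.

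Suppose that $\P(\log Z(G_N)\le N(\Phi-\eps))\ge\eee^{-CN}$ along a subsequence, and condition on this event. We construct a tame $G_N'\in\cG_N$ that, with probability tending to one, differs from $G_N$ in $o(N)$ edges. Theorem~\ref{thm:count}(ii) then gives $\log Z(G_N')\ge N(\Phi-\eps/2)$ with probability tending to one, a contradiction.

There are $N^{dN/2}\eee^{O(N)}$ regular graphs, and a set of $dN/2-r$ edges lies in at most $(2r-1)!!$ of them. So the expected number of families of $k$ disjoint cycles of bounded length is at most $\eee^{O(N)}/k!$, even after conditioning. Hence, with probability tending to one, we can delete $o(N)$ edges to make the girth at least some $\gamma_N\to\infty$.

Consider a graph with this girth, maximum degree at most $j\ge2$, and $jN/2-o(N)$ edges. The constant edge weights $(1-1/\gamma_N)/j$ sum to at most $1$ at each vertex and to at most $(|S|-1)/2$ inside each odd set $S$. By Edmonds' theorem \cite{Ed} they are a convex combination of matchings, so there is a matching with $N/2-o(N)$ edges. Remove it, together with one edge at each uncovered vertex of degree $j$, and continue with $j-1$. We obtain $d$ disjoint matchings, with $N/2-r_i$ edges each, where $r=\sum_ir_i=o(N)$.

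Complete them independently and uniformly to perfect matchings, and call the result $G_N'$. Summing over the sets of retained edges, we get for every $G\in\cG_N$
\[
\P(G_N'=G)\le2^{dN/2}\,\eee^{O(N)}N^{-dN/2}\max_{(r_i)}\frac{(2r-1)!!}{\prod_i(2r_i-1)!!}\le\frac{\eee^{O(N)}}{|\cG_N|}.
\]
So $G_N'$ is tame, as required.

The statement for ground states follows from \eqref{eq:ground}. For the independence number take $A=\{0,1\}$, $J(a,b)=-ab$, and $g$ the density of ones. For the maximum cut take $A=\{\pm1\}$, $J(a,b)=1\{a\ne b\}$ and $g=0$. For minus the minimum bisection take $A=\{\pm1\}$, $J(a,b)=-1\{a\ne b\}$, and $g$ equal to $-d$ times the absolute magnetization.
\end{proof}

\begin{rem}
For $p=c/N$, the directed graph in \cite{KLS} differs from $G(N,2p-p^2)$ only by loops and double edges, whose number has bounded exponential moments. So Theorem~\ref{thm:ER} covers that model at every temperature. Our proofs do not identify the true speed of the lower tail in Theorem~\ref{thm:reg}.
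\end{rem}

\end{document}
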